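\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\no}[1]{\|#1\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Amb}{Amb}
\DeclareMathOperator{\sign}{sign}

\title[Two Sticks with a Common End]{Two Sticks with a Common End:\\ Counterexamples to Stechkin's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B20, 41A65, 46B26, 49J50}

\begin{document}

\begin{abstract}
Let $M$ be a closed subset of a strictly convex Banach space, and call a point ambiguous if it has two nearest points in $M$. Stechkin's conjecture, which goes back to 1963, asserts that the ambiguous points form a set of the first category. We show that it is false, even if the norm is also G\^ateaux differentiable and every unit vector is strongly exposed. In our example the typical point of a certain ball is the midpoint of two of its nearest points. We also show that every strictly convex space containing $\ell^1(\omega_1)$ has an equivalent strictly convex norm and a closed subset in which the typical point of the whole space has uncountably many nearest points. This applies to renormings of $\ell^\infty$ and $L^\infty(0,1)$.
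\end{abstract}
\maketitle

\centerline{{\scshape Introduction}}\vskip.1in
\setcounter{section}{1}

The question treated here comes from the theory of distance functions. A ray of the distance function to a set $M$ is a segment which runs to a point $x$ from a nearest point of $x$ in $M$. Caffarelli and Crandall \cite{sticks} call such segments ``sticks,'' and study how two of them constrain one another. They begin with the fact that, in a strictly convex norm, sticks cannot cross. Two sticks may still end at the same point, and that point is then a singularity of the distance function. We ask how large the set of these common ends can be. Our main result, Theorem \ref{smooth} below, is that it can fill a ball up to a set of the first category, in a norm which is both strictly convex and smooth.

The data of the problem are a real Banach space $X$ with norm $\no{\cdot}$ and a nonempty closed set $M\subset X$. The \emph{ambiguous locus} of $M$ is
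\[
\Amb(M):=\{x\in X:\ \no{x-m}=\no{x-\bar m}=\dist(x,M)\text{ for some }m\ne\bar m\text{ in }M\}.
\]
Suppose that the norm is strictly convex, that $m$ is a nearest point to $x$, and that $x'$ lies strictly between $m$ and $x$. If $\bar m$ is a nearest point to $x'$, then
\[
\no{x-m}\le\no{x-\bar m}\le\no{x-x'}+\no{x'-\bar m}\le\no{x-x'}+\no{x'-m}=\no{x-m}.
\]
Equality holds throughout, and strict convexity forces $\bar m=m$. Hence $\Amb(M)$ has no interior points. This was observed by Stechkin \cite{stechkin} in 1963. He went on to prove that $\Amb(M)$ is of the first category if the norm is \emph{locally uniformly convex}, that is, if for each unit vector $x$
\begin{equation}\label{lur}
\no{x_j}\le1,\quad \no{x+x_j}\to2\quad\text{imply}\quad x_j\to x.
\end{equation}
The assertion that $\Amb(M)$ is of the first category in every strictly convex Banach space is known as \emph{Stechkin's conjecture}; see \cite{cobzas,rz}.

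We disprove the conjecture in two strong forms. A set is \emph{residual} if its complement is of the first category. A unit vector $x$ is \emph{strongly exposed} if there is a functional $f$ with $\no f=f(x)=1$ such that $\no{x_j}\le1$ and $f(x_j)\to1$ imply $x_j\to x$.

\begin{theorem}\label{smooth}
There are a Banach space $(X,\no\cdot)$, a closed bounded set $M\subset X$ and a nonempty open set $U\subset X$ with the following properties.
\begin{itemize}
\item[(a)] The norm is strictly convex and G\^ateaux differentiable away from $0$, and every unit vector is strongly exposed.
\item[(b)] $X$ is weakly $K$-analytic.
\item[(c)] Each point of a residual subset of $U$ is the midpoint of two distinct nearest points in $M$.
\end{itemize}
\end{theorem}

The space of Theorem \ref{smooth} is built for the purpose. If smoothness is not required, the conjecture fails in classical spaces, and it fails everywhere in them.

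\begin{theorem}\label{classical}
Let the Banach space $X$ admit an equivalent strictly convex norm and contain a subspace isomorphic to $\ell^1(\omega_1)$. Then there are an equivalent strictly convex norm on $X$ and a closed nowhere dense set $M\subset X$ such that the points with uncountably many nearest points in $M$ form a residual subset of $X$.
\end{theorem}

The hypotheses hold for $\ell^\infty$, for $L^\infty(0,1)$, for the space of measures on $[0,1]$, and for $\ell^1(\omega_1)$ itself. No axioms beyond the usual ones of set theory are used.

Section \ref{cycles} gives a criterion for a family of segments to consist of rays of a distance function. In Section \ref{explicit} we write down a first counterexample by a formula; it can be read independently of the rest. Section \ref{rounding} shows how to make a norm strictly convex, or smooth as well, without disturbing a given family of sticks. Theorem \ref{classical} is proved in Section \ref{ellone}, and Theorem \ref{smooth} in Sections \ref{main} and \ref{verify}.

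The known positive results leave little room for these examples. The conjecture holds in separable spaces, by Konyagin \cite{konyagin} and Zaj\'\i\v cek \cite{zajicek}. Thus the phenomenon does not occur in the finite dimensional setting of \cite{sticks}, and the density $\omega_1$ reached in Theorem \ref{classical} is the least possible. By a theorem of Fabian and Preiss \cite{fp}, recalled at the end of Section \ref{verify}, the conjecture holds in every subspace of a space which contains a dense continuous linear image of an Asplund space. Consequently, in Theorem \ref{smooth} one cannot replace ``G\^ateaux'' by ``Fr\'echet,'' nor ``weakly $K$-analytic'' by ``weakly compactly generated.'' Stechkin's own hypothesis \eqref{lur} holds in our example at all unit vectors outside a closed discrete set. We know of no earlier counterexample to the conjecture.

Some of our tools are borrowed. The passage from cycles to a potential in Section \ref{cycles} is Rockafellar's \cite{rock}. The idea of obtaining weakly $K$-analytic spaces from families of ``admissible'' sets is Talagrand's \cite{tal}. Minimal compact preimages, and the gluing of norms by locally finite sums, are standard devices. Apart from two results quoted in Section \ref{verify}, which are needed only for Theorem \ref{smooth}, the paper is self-contained.

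\tableofcontents

\section{Cycles of Sticks and the Distance Function}\label{cycles}

Let $p$ be a norm on $X$, and let $A\subset X$ be a nonempty set of $p$-diameter at most $1/4$. Suppose that a vector $e(x)$ with $p(e(x))=1$ is given for each $x\in A$. We want each $x\in A$ to have nearest points in both directions $\pm e(x)$. Define the cost of a step from $x$ to $x'$ by
\begin{equation}\label{cost}
c(x,x'):=\min_\pm\, p\big(x'-x\pm e(x)\big)-1.
\end{equation}
The triangle inequality gives
\begin{equation}\label{clip}
|c(x,x')|\le p(x'-x)\le\tfrac14,\qquad |c(x,x')-c(x,x'')|\le p(x'-x'').
\end{equation}
A \emph{path} is a finite sequence in $A$, and its cost is the sum of the costs of its steps. A \emph{cycle} of $m$ points is a path $x_1,\dots,x_m,x_{m+1}=x_1$; its indices are read modulo $m$.

The inequalities $c(x,x')\ge0$ and $c(x',x)\ge0$ are the two sticks condition of \cite{sticks} for the unit sticks $[x\pm e(x),x]$ and $[x'\pm e(x'),x']$. If we are free to choose the lengths, it is enough to have this condition on average around each cycle.

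\begin{proposition}\label{potential}
Assume that every cycle has nonnegative cost. Then there are a closed bounded set $M$ and a function $d:A\to[1/4,3/4]$ with the following property. If $\no\cdot\ge p$ is a norm and $\no{e(x)}=1$ for all $x\in A$, then both $x+d(x)e(x)$ and $x-d(x)e(x)$ are $\no\cdot$-nearest points to $x$ in $M$, for every $x\in A$.
\end{proposition}

\begin{proof}
Fix $x_*\in A$, and let $d(x)-1/2$ be the infimum of the costs of the paths from $x_*$ to $x$. This infimum is at most $c(x_*,x)$, and by assumption it is at least $-c(x,x_*)$. Hence $1/4\le d\le3/4$. Clearly $d(x')\le d(x)+c(x,x')$. Let $M$ be the closure of the set of points $x\pm d(x)e(x)$, $x\in A$. For $x,x'\in A$,
\[
p\big(x'-x\mp d(x)e(x)\big)\ge p\big(x'-x\mp e(x)\big)-(1-d(x))\ge c(x,x')+d(x)\ge d(x').
\]
Thus $\no{x'-m}\ge p(x'-m)\ge d(x')$ for all $m\in M$, with equality at $m=x'\pm d(x')e(x')$.
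\end{proof}

\section{An Explicit Norm}\label{explicit}

The mechanism common to all our examples is easiest to see here. A point has only countably many nonzero coordinates, and its two sticks use a further coordinate, selected by the position of the point, with opposite signs.

Let $T=\R/\pi\mathbb Z$ and $X=\R^2\times\ell^1(T)$. For $x=(z,y)$ put $|x|_1=|z|+|y|_1$, where $|z|$ is the Euclidean norm. Write $\omega_\theta=(\cos\theta,\sin\theta)$. Here and below, $\delta$ with a subscript denotes a coordinate unit vector. The function $\kappa(t)=\exp(-\sin^2t)=e^{-1/2}\exp(\frac12\cos2t)$ on $T$ has strictly positive Fourier coefficients. Therefore
\[
Q(y):=\sum_{\sigma,\tau\in T}\kappa(\sigma-\tau)y(\sigma)y(\tau)
\]
is a positive definite quadratic form on $\ell^1(T)$. With $|y|$ denoting the coordinatewise absolute value, define
\begin{equation}\label{formula}
\begin{split}
\no{(z,y)}:={}&\frac{\sqrt2}3\big(|z|^2+Q(|y|)\big)^{1/2}\\
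&+\max_{\theta}\Big(\frac23\,z\cdot\omega_\theta+\sum_{\sigma\in T}\Big(1-\frac{\kappa(\sigma-\theta)}3\Big)|y(\sigma)|\Big).
\end{split}
\end{equation}

\begin{proposition}\label{first}
Formula \eqref{formula} defines a strictly convex norm equivalent to $|\cdot|_1$. In this norm, the ambiguous locus of $M=\{x:|x|_1=1\}$ is residual in the open set $\{x:|x|_1<1\}$.
\end{proposition}

\begin{proof}
The right side of \eqref{formula} is even in $z$, sublinear in the pair $(z,|y|)$, and strictly increasing in $|y|$. So the triangle inequality holds. Equality for nonzero vectors $(z,y)$, $(z',y')$ forces $|y+y'|=|y|+|y'|$. It also forces $(z',|y'|)=\lambda(z,|y|)$ with $\lambda>0$, because the first term comes from an inner product. Hence $(z',y')=\lambda(z,y)$.

Clearly $\no x\le2|x|_1$. If $z=|z|\omega_\theta$, the Cauchy--Schwarz inequality gives
\[
\sqrt2\big(|z|^2+Q(|y|)\big)^{1/2}\ge|z|+\sum_\sigma\kappa(\sigma-\theta)|y(\sigma)|,
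\]
and so $\no x\ge|x|_1$. Since $1-\kappa(t)\le\sin^2t\le2(1-\cos t)$, we also have
\[
\no{(\omega_\theta,\pm\delta_\theta)}=\tfrac23+\max_t\big(\tfrac23\cos t+1-\tfrac13\kappa(t)\big)=2.
\]
Now let $x=(z,y)$ satisfy $|x|_1=1-2a<1$, $z=|z|\omega_\theta$ and $y(\theta)=0$. Then $\dist(x,M)\ge2a$, and the two points $x+a(\omega_\theta,\pm\delta_\theta)$ lie in $M$ at distance $2a$ from $x$.

It remains to see that the set where $z\neq0$ and $|y(\theta)|>1/n$ is nowhere dense for each $n$. Near a given point, only finitely many coordinates of $y$ can exceed $1/n$ in absolute value. So this set is locally contained in a finite union of closed hyperplanes.
\end{proof}

\section{Rounding a Norm: Preliminaries}\label{rounding}

In the remaining examples we first arrange the sticks for a convenient norm $p$. We then increase the norm in all directions except those of the sticks.

Let $(X,p)$ be a Banach space. A nonempty set $E=-E$ of unit vectors is \emph{roundable} if it contains no nontrivial segment and
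\begin{equation}\label{roundable}
x\in\overline{\conv}\,E,\quad p(x)=1\quad\text{imply}\quad x\in E.
\end{equation}
A class $\mathcal N$ of norms is \emph{dense} if, for every equivalent norm $N$ and every $0<\theta<1$, some $q\in\mathcal N$ satisfies $(1-\theta)N\le q\le N$. If $X$ has one equivalent strictly convex norm $|\cdot|$, then the strictly convex norms are dense, since $N+\varepsilon|\cdot|$ is strictly convex.

\begin{lemma}\label{round}
Let $E$ be roundable, and let $\mathcal N$ be a dense class of strictly convex norms. Then there is an equivalent strictly convex norm $\no\cdot\ge p$, with $\no e=1$ for $e\in E$, such that:
\begin{itemize}
\item[(a)] If $\no{x_j}\le1$ and $p(x_j)\to1$, then $\dist(x_j,\conv E)\to0$.
\item[(b)] If the norms in $\mathcal N$ are locally uniformly convex, then \eqref{lur} holds at every unit vector $x\notin E$.
\item[(c)] If the norms in $\mathcal N$ are G\^ateaux differentiable away from $0$, and $p$ is G\^ateaux differentiable at the points of $E$, then $\no\cdot$ is G\^ateaux differentiable away from $0$.
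\end{itemize}
\end{lemma}

\begin{proof}
Put
\[
r(x):=\inf\{t+2p(x-tv):\ t\ge0,\ v\in\conv E\}.
\]
Since $p(x)\le t+p(x-tv)$, this is a norm with $p\le r\le2p$, and $r=1$ on $E$. The same inequality, applied to nearly optimal $t_j,v_j$, shows that
\begin{equation}\label{near}
p(x_j)\to1,\quad r(x_j)\to1\quad\text{imply}\quad\dist(x_j,\conv E)\to0.
\end{equation}
For $n\ge1$ let $\theta_n=2^{-n}$ and $N_n=p+\theta_n(r-p)$. Choose $q_n\in\mathcal N$ with $(1-\theta_n^2)N_n\le q_n\le N_n$, and define
\[
\psi_n(t):=\theta_n^{-4}\big((t-1-\theta_n^2)^+\big)^2,\qquad
\Psi:=\sum_{n}\psi_n\circ q_n,\qquad B:=\{\Psi\le1\}.
\]
The set $B$ is closed, convex and symmetric. From $\theta_n(r-p)\le\theta_n^2+(r-p)^2/4$ we get
\begin{equation}\label{inside}
\{p+(r-p)^2/4\le1\}\subset B.
\end{equation}
So $B$ contains $E$ and a neighborhood of $0$. On $B$ we have $q_n\le1+2\theta_n^2$, and hence
\begin{equation}\label{outside}
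p+\theta_n(r-p)\le1+4\theta_n^2\quad\text{for all }n.
\end{equation}
In particular $p\le1$ on $B$. Thus $B$ is the unit ball of an equivalent norm $\no\cdot\ge p$ which equals $1$ on $E$. If $x_j\in B$ and $p(x_j)\to1$, then $r(x_j)\to1$ by \eqref{outside}, and (a) follows from \eqref{near}.

By (a) and \eqref{roundable}, a unit vector $x\notin E$ has $p(x)<1$. On each set $\{p\le\lambda\}$ with $\lambda<1$, all but finitely many terms of $\Psi$ vanish, and $\Psi$ is Lipschitz there. It follows that $\Psi(x)=1$.

Let $x$ be such a vector, and let $x_j\in B$ satisfy $\no{m_j}\to1$, where $m_j=(x+x_j)/2$. Since $p(m_j)\le(1+p(x))/2<1$, comparison with $m_j/\no{m_j}$ shows that $\Psi(m_j)\to1$. The quantities
\[
\tfrac12\psi_n(q_n(x))+\tfrac12\psi_n(q_n(x_j))-\psi_n(q_n(m_j))
\]
are nonnegative, and their sum over $n$ is at most $1-\Psi(m_j)$. So each tends to $0$ as $j\to\infty$. Choose $n$ with $\psi_n(q_n(x))>0$. The function $\psi_n$ is convex and nondecreasing, and it is strictly so near $q_n(x)$. Hence $q_n(x_j)\to q_n(x)$ and $q_n(m_j)\to q_n(x)$. This proves (b). Applied to a constant sequence, it shows that $x$ lies on no nontrivial segment of the unit sphere. As $E$ contains no segment, the norm is strictly convex.

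For (c), let $x$ be a unit vector. Let $g$ be the derivative at $x$ of $\Psi$ if $x\notin E$, and of $p$ if $x\in E$. In both cases $g\ne0$, and $g(v)<0$ implies $x+tv\in B$ for small $t>0$. In the second case this follows from \eqref{inside}, because $(r-p)(x+tv)=O(t)$. So every functional supporting $B$ at $x$ is a multiple of $g$, and the norm is G\^ateaux differentiable at $x$.
\end{proof}

\section{Spaces Containing $\ell^1(\omega_1)$}\label{ellone}

\subsection{A Roundable Family of Sticks}

Let $\N=\{0,1,\dots\}$ and $\Lambda=\omega_1\times\N$. We call $\{\beta\}\times\N$ the \emph{block} $\beta$. In $\ell^1(\Lambda)$ consider the unit vectors
\[
b_{\beta,n}:=\frac1{2n}\sum_{i<n}\delta_{\beta,i}-\frac12\delta_{\beta,n}\quad(1\le n<\infty),\qquad
b_{\beta,\infty}:=\sum_{i\ge0}2^{-i-1}\delta_{\beta,i}.
\]
Say that two vectors \emph{conflict} if they have strictly opposite signs at some coordinate. For fixed $\beta$, any two of the vectors $\pm b_{\beta,n}$, $1\le n\le\infty$, conflict and are at least $1/2$ apart.

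For each $\alpha<\omega_1$ fix positive weights $w_{\alpha\beta}$, $\beta\le\alpha$, with sum $1$ and with $w_{\alpha\alpha}\ge1/2$. Let $E$ consist of all vectors
\begin{equation}\label{stick}
e=\sum_{\beta\le\alpha}\pm w_{\alpha\beta}\,b_{\beta,n_\beta},\qquad n_\beta<\infty\text{ for }\beta<\alpha,\quad n_\alpha=\infty,
\end{equation}
with arbitrary signs. We call $\alpha$ the \emph{height} of $e$. Two different members of $E$ conflict in the first block where their signs or indices $n_\beta$ differ.

\begin{lemma}\label{ellround}
The set $E$ is roundable in $\ell^1(\Lambda)$.
\end{lemma}

\begin{proof}
The midpoint of conflicting unit vectors has norm less than $1$, so $E$ contains no segment. Next, $E$ is closed. Indeed, a convergent sequence in $E$ has only finitely many heights, since $w_{\alpha\alpha}\ge1/2$. Along a subsequence of constant height, the component in each block is eventually constant.

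Let $v\in\overline{\conv}\,E$ and $|v|_1=1$. Write $v=\lim_n\int e\,d\mu_n(e)$ with finitely supported probability measures $\mu_n$ on $E$. Fix $0<\eta<1$. For $i\ge1$ let $f_i$ be the restriction of $\sign v$ to a finite set $F_i$, chosen so that $f_i(v)>1-\eta4^{-i}$. Put
\[
E_j:=\{e\in E:\ f_i(e)\ge1-2^{-i}\text{ for }1\le i\le j\}.
\]
By Markov's inequality, $\mu_n(E_j)\ge1-\eta$ for fixed $j$ and large $n$. In particular $E_j\neq\emptyset$. A member of $E_j$ has mass at most $2^{-i}$ outside $F_i$ for $i\le j$. So every sequence $e_j\in E_j$ is relatively compact. Its limit points lie in $E$, and have the sign of $v$ wherever they do not vanish. Two such vectors cannot conflict, so there is only one, say $e_*$, and it does not depend on $\eta$. Therefore $\sup_{e\in E_j}|e-e_*|_1\to0$, and $|v-e_*|_1\le2\eta$. Hence $v=e_*\in E$.
\end{proof}

\subsection{The Sticks of a Typical Point}

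Let $X$, with norm $|\cdot|$, be as in Theorem \ref{classical}. Put $\Sigma=\{\pm1\}^\Lambda$. Let $\mathcal T$ be the set of functions $\tau$, from a finite subset of $\Lambda$ to $\{\pm1\}$, which take both signs on every block that their domain meets. Write $[\tau]$ for the set of $\sigma\in\Sigma$ which extend $\tau$. Each nonempty open subset of $\Sigma$ contains some $[\tau]$.

The set $\mathcal T$ has cardinality $\omega_1$. We may therefore label the unit vectors of a copy of $\ell^1(\omega_1)$ in $X$ as $\delta_\lambda$, $\lambda\in\Lambda$, and $\delta_\tau$, $\tau\in\mathcal T$. In particular we regard $Y=\ell^1(\Lambda)$ as a closed subspace of $X$. By the Hahn--Banach theorem there is a constant $C$ such that, for each $\sigma\in\Sigma$, some $f\in X^*$ satisfies
\[
|f|\le C,\qquad f(\delta_\lambda)=\sigma(\lambda)\ \ (\lambda\in\Lambda),\qquad f(\delta_\tau)=1_{[\tau]}(\sigma)\ \ (\tau\in\mathcal T).
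\]
All these $f$ together form a weak$^*$ compact set, which $\pi(f):=\sigma$ maps continuously onto $\Sigma$. By Zorn's lemma it has a minimal compact subset $K$ with $\pi(K)=\Sigma$. The sets $K_\tau:=K\cap\pi^{-1}[\tau]$ are nonempty, and are open and closed in $K$. If $W\subset K$ is nonempty and relatively open, then $\pi(K\setminus W)$ is a proper closed subset of $\Sigma$. Hence $W$ contains some $K_\tau$.

Define $m(x):=\max_{f\in K}f(x)$, and note that $m(y)=|y|_1$ for $y\in Y$.

\begin{lemma}\label{typical}
For each $x$ in a residual subset of $X$, there are uncountably many $e\in E$ such that $m(x+te)=m(x)+t$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Say that $\tau$ \emph{captures} $x$ if $f(x)<m(x)$ for all $f\in K\setminus K_\tau$. Say that $\tau$ is \emph{$\varepsilon$-good} for $x$ if $f(x)>m(x)-\varepsilon$ for all $f\in K_\tau$. By compactness, both conditions are open in $x$.

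Suppose that $\tau$ captures $x$, and let $0<t<\varepsilon$. The set $\{f\in K_\tau:f(x)>m(x)-t\}$ is nonempty and relatively open, so it contains some $K_{\tau'}$. Then $[\tau']\subset[\tau]$, so $\tau'$ extends $\tau$. Put $x'=x+t\delta_{\tau'}$. We have
\[
m(x)<f(x')\le m(x)+t\ \text{ on }K_{\tau'},\qquad f(x')\le m(x)\ \text{ on }K\setminus K_{\tau'}.
\]
Thus $\tau'$ captures $x'$ and is $\varepsilon$-good for it. Moreover, $x'\to x$ as $t\to0$.

Start with $\mathcal V_0=\{X\}$ and the empty function $\tau_X$. Given $\mathcal V_{n-1}$, let $\mathcal V_n$ be a maximal disjoint family of nonempty open sets $V'$ of the following kind: $V'$ lies in some $V\in\mathcal V_{n-1}$, and some extension $\tau_{V'}\in\mathcal T$ of $\tau_V$ captures, and is $(1/n)$-good for, all points of $V'$. By the preceding paragraph, each union $\bigcup\mathcal V_n$ is dense.

Let $x$ belong to all these unions. It determines an increasing sequence in $\mathcal T$, whose union $\tau_\infty$ meets only countably many blocks and takes both signs on each of them. If $f\in K$ and $\pi(f)$ extends $\tau_\infty$, then $f(x)=m(x)$. Let $\alpha$ be any block which $\tau_\infty$ does not meet. Extend $\tau_\infty$ to some $\sigma\in\Sigma$ which is constant on the block $\alpha$ and on no other block. By \eqref{stick} there is an $e\in E$ of height $\alpha$ which has the signs of $\sigma$ on its support. If $f\in K$ and $\pi(f)=\sigma$, then
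\[
m(x)+t=f(x+te)\le m(x+te)\le m(x)+t.
\]
There are uncountably many choices of $\alpha$.
\end{proof}

\noindent{\it Proof of Theorem \ref{classical}.}
Choose $a>0$ with $|y|_1\ge a|y|$ on $Y$. For $x\in X$ and $y\in Y$,
\[
m(x)\ge|y|_1-C|x-y|\ge a|x|-(a+C)|x-y|.
\]
So the continuous sublinear function
\[
P(x):=m(x)+(a+C)\inf_{y\in Y}|x-y|
\]
satisfies $P(x)\ge a|x|$. Then $p(x):=\max(P(x),P(-x))$ is an equivalent norm which agrees with $|\cdot|_1$ on $Y$. Lemmas \ref{ellround} and \ref{round} provide an equivalent strictly convex norm $\no\cdot\ge p$ which equals $1$ on $E$.

Let $\Omega$ be the bounded open set $\{P<1\}$. If $x\in\Omega$ and $x'\notin\Omega$, then $\no{x'-x}\ge P(x'-x)\ge1-P(x)$. If $x$ and $e$ are as in Lemma \ref{typical}, then $P(x+te)=P(x)+t$, since $e\in Y$. Hence $x+(1-P(x))e$ lies on $\partial\Omega$ and is a nearest point to $x$ in $X\setminus\Omega$.

Finally, take a maximal disjoint family of sets $x+\lambda\Omega$, $\lambda>0$, and let $M$ be the complement of their union. As $\Omega$ is bounded, this union is dense. The set $M$ contains the boundary of each member of the family. So the points with uncountably many nearest points in $M$ are residual in each member, and therefore in $X$.\hfill$\square$

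\section{Two Sticks in a Smooth Space}\label{main}

In the examples so far, the distance function is concave where the ambiguous points are found. In a space with a G\^ateaux differentiable norm, continuous concave functions are G\^ateaux differentiable on a residual set \cite{ppn}. So those constructions cannot give Theorem \ref{smooth}. We will instead prescribe the sticks, and obtain $M$ from Proposition \ref{potential}.

\subsection{The Space}

Let $\mathcal G$ be the set of infinite subsets of $\N$, and let $\Gamma=\R\times\mathcal G$. For $\gamma=(s_\gamma,G_\gamma)\in\Gamma$ and $k\in\N$ put
\[
\gamma[k]:=\min\{i\in G_\gamma:\ i\ge k\},\qquad \varepsilon_k:=4^{-k-3}.
\]

\begin{definition}\label{adm}
A finite set $F\subset\Gamma$ is \emph{$k$-admissible} if
\begin{itemize}
\item[(i)] $0<|s_\gamma-s_\beta|\le2^{-k}$ for distinct $\gamma,\beta\in F$, and
\item[(ii)] for each $i$, at most $4^{i+3}$ members $\gamma$ of $F$ have $\gamma[k]=i$.
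\end{itemize}
\end{definition}

Let $Z$ be a Hilbert space whose dimension is the cardinal $\mathfrak c$ of the continuum. Denote its norm by $|\cdot|$, and fix a linear functional $s$ of norm $1$ on $Z$. For $z\in Z$ and $y:\Gamma\to\R$ define
\begin{equation}\label{p}
p(z,y):=\sup_{k,F}\Big(2^{-k}|z|+\sum_{\gamma\in F}(1-\varepsilon_{\gamma[k]})\,|y(\gamma)|\Big),
\end{equation}
the supremum being over $k\in\N$ and $k$-admissible sets $F$. Singletons are $k$-admissible for every $k$, so
\[
p(z,y)\ge|z|=p(z,0),\qquad p(z,y)\ge|y(\gamma)|,\qquad p(0,\delta_\gamma)=1.
\]
The pairs with $p<\infty$ form a Banach space. Let $X$ be the closure in it of the pairs for which $y$ has finite support. Then $X\subset Z\times c_0(\Gamma)$, and $X$ has a dense subset of cardinality $\mathfrak c$. We write $\delta_\gamma$ for $(0,\delta_\gamma)$.

\subsection{Cells and Sticks}

Let $(z_\alpha,y_\alpha)$, $\alpha<\mathfrak c$, be dense in $X$, and fix $k\in\N$. By transfinite recursion choose $z'_\alpha=z_\alpha+2^{1-k}u_\alpha$, where $u_\alpha$ is a unit vector orthogonal to $z_\alpha$ and to all $z'_\beta$ with $\beta<\alpha$. The points $z'_\alpha$ are at least $2^{1-k}$ apart. The open $p$-balls of radius $\varepsilon_k/2$ about the points $(z'_\alpha,y_\alpha)$ are the \emph{cells of generation $k$}. They have diameter at most $\varepsilon_k$, and
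\begin{equation}\label{sep}
|z-z'|\ge2^{-k}\quad\text{if $(z,y)$, $(z',y')$ lie in different cells of generation $k$.}
\end{equation}
Every point of $X$ is within $2^{2-k}$ of a cell of generation $k$.

Let $G(x)$ be the set of $k$ such that $x$ lies in a cell of generation $k$. Put $U=\{p<1/8\}$, and let $A$ be the set of $x=(z,y)\in U$ for which $G(x)$ is infinite and
\begin{equation}\label{fresh}
y(\gamma)=0\quad\text{whenever}\quad s_\gamma=s(z).
\end{equation}
The set $A$ is residual in $U$. Indeed, for each $n$ the union of the cells of generation at least $n$ is open and dense. Moreover, the set where $|y(\gamma)|>1/n$ for some $\gamma$ with $s_\gamma=s(z)$ is nowhere dense. This is because, near any point, only finitely many $\gamma$ can occur, so the set lies locally in finitely many hyperplanes.

For $x=(z,y)\in A$ we define
\[
\gamma(x):=(s(z),G(x)),\qquad e(x):=\delta_{\gamma(x)}.
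\]
Costs are now given by \eqref{cost}.

\subsection{The Cost of a Cycle}

\begin{theorem}\label{nonneg}
Every cycle in $A$ has nonnegative cost.
\end{theorem}

Some remarks may help in reading the proof. A step from $x$ can have negative cost only by making the coordinate $\gamma(x)$ nonzero. In a cycle this coordinate has to return to zero. The gain is then repaid, provided that the coordinates outstanding at any one time form an admissible set. If the cycle stays for many steps in one cell, they need not do so. But such a stay is almost a shorter cycle, and we remove it by induction, at a price comparable to the diameter of the cell. The cells are so small, compared with their separation \eqref{sep}, that the motion in $Z$ pays for all of these removals.

We fix $k$ for the moment. For $x\in A$, let $C(x)$ be the cell of generation $\gamma(x)[k]$ which contains $x$, and put $\varepsilon(x):=\varepsilon_{\gamma(x)[k]}$. Thus $C(x)$ has diameter at most $\varepsilon(x)\le\varepsilon_k$. For a cycle of points $x_j=(z_j,y_j)$ we write
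\[
s_j=s(z_j),\qquad\gamma_j=\gamma(x_j),\qquad V=\sum_{j=1}^m|z_{j+1}-z_j|,\qquad S=\sum_{j=1}^m\varepsilon(x_j).
\]
We call $V$ the \emph{length}, and use the same word for paths. The cycle is \emph{$k$-reduced} if the numbers $s_j$ differ by at most $2^{-k}$, and no cell occurs more than twice in the list $C(x_1),\dots,C(x_m)$. By \eqref{sep}, a $k$-reduced cycle satisfies
\begin{equation}\label{count}
\#\{j:\ \gamma_j[k]=i\}\le2(1+2^iV)\quad\text{for }i\ge k.
\end{equation}

\begin{lemma}\label{reduced}
A $k$-reduced cycle has cost at least $\frac34\,2^{-k}V-2S$.
\end{lemma}

\begin{proof}
First assume that $V\le2^{k+3}$. We claim that then
\begin{equation}\label{short}
\cost\ge2^{-k}V-S.
\end{equation}
For each $j$ let $j^*\in(j,j+m]$ be the first index with $s_{j^*}=s_j$, and let $I_j=\{j+1,\dots,j^*-1\}$, read modulo $m$. By \eqref{fresh}, $y_{j^*}(\gamma_j)=0$. Hence
\begin{equation}\label{repay}
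|y_{j+1}(\gamma_j)|\le\sum_{l\in I_j}|y_{l+1}(\gamma_j)-y_l(\gamma_j)|.
\end{equation}
Fix $l$. If $l\in I_j$, then $s_j\ne s_l$, and $j$ is the last index before $l$ at which the value $s_j$ is taken. So the numbers $s_l$ and $s_j$, for $l\in I_j$, are all different. The right side of \eqref{count} is at most $2+2^{i+k+4}\le4^{i+3}$. It follows that
\[
F_l:=\{\gamma_l\}\cup\{\gamma_j:\ l\in I_j\}
\]
is $k$-admissible. Since $y_l(\gamma_l)=0$, the coordinate $\gamma_l$ of $x_{l+1}-x_l\pm\delta_{\gamma_l}$ has absolute value at least $1-|y_{l+1}(\gamma_l)|$. Using $k$ and $F_l$ in \eqref{p}, we find
\[
\begin{split}
c(x_l,x_{l+1})\ge{}&2^{-k}|z_{l+1}-z_l|-\varepsilon(x_l)-(1-\varepsilon(x_l))\,|y_{l+1}(\gamma_l)|\\
&+\sum_{j:\ l\in I_j}(1-\varepsilon(x_j))\,|y_{l+1}(\gamma_j)-y_l(\gamma_j)|.
\end{split}
\]
Summing over $l$ and using \eqref{repay} gives \eqref{short}.

Now let $V>2^{k+3}$. Each step has length at most $1/4$. So we can cut the cycle into two or more consecutive paths, each with length $V'$ between $2^k$ and $2^{k+2}$. Close each path by a step from its last point to its first. The result is a $k$-reduced cycle to which \eqref{short} applies. The closing step costs at most $1/4\le2^{-k}V'/4$. Therefore the path has cost at least $\frac342^{-k}V'-S'$, where $S'$ is the sum of $\varepsilon(x_j)$ over its points. Each index belongs to at most two of the paths, and the lemma follows by addition.
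\end{proof}

\noindent{\it Proof of Theorem \ref{nonneg}.}
We use induction on the number $m$ of points. Suppose first that all $s_j$ are equal, as is the case if $m=1$. Then $y_j(\gamma_j)=y_{j+1}(\gamma_j)=0$ by \eqref{fresh}, so every step has nonnegative cost.

Otherwise, number the cycle so that $s_1$ is the least of the $s_j$, and let $s_q$, $1<q\le m$, be the greatest. Choose $k$ with
\[
2^{-k-1}<s_q-s_1\le2^{-k}.
\]
Since $\varepsilon_k<2^{-k-1}$, we have $C(x_1)\ne C(x_q)$. Split the cycle into the paths $x_1,\dots,x_q$ and $x_q,\dots,x_{m+1}$. Each has at most $m$ points.

Let $w_0,\dots,w_n$ be either path. Put $a_0=0$. Given $a_\nu$, let $b_\nu$ be the last index with $C(w_{b_\nu})=C(w_{a_\nu})$. Stop if $b_\nu=n$, and otherwise put $a_{\nu+1}=b_\nu+1$. The points $v_\nu:=w_{b_\nu}$ form a new path, and the cells $C(v_\nu)$ are all different. This path begins in $C(w_0)$ and ends at $w_n$.

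The portion $w_{a_\nu},\dots,w_{b_\nu}$ is not the whole of the old path, so it has fewer than $m$ points. By \eqref{clip} it can be closed by a step of cost at most $\varepsilon(v_\nu)$. By the induction hypothesis, its cost is at least $-\varepsilon(v_\nu)$. Again by \eqref{clip},
\[
c(w_{b_\nu},w_{a_{\nu+1}})\ge c(v_\nu,v_{\nu+1})-\varepsilon(v_{\nu+1}).
\]
So the cost of the old path is at least that of the new one, less $2\sum_\nu\varepsilon(v_\nu)$.

Join the two new paths into a cycle, by one step within $C(x_q)$ and one within $C(x_1)$. These two steps cost at most $\varepsilon(x_q)+\varepsilon(x_1)$. The new cycle is $k$-reduced and contains $x_1$ and $x_q$. With $V$ and $S$ referring to the new cycle, Lemma \ref{reduced} gives
\[
\cost(\text{old cycle})\ge\cost(\text{new cycle})-3S\ge\tfrac34\,2^{-k}V-5S.
\]
Now $V\ge2(s_q-s_1)>2^{-k}$. Hence, by \eqref{count},
\[
S\le\sum_{i\ge k}2(1+2^iV)\,\varepsilon_i\le4V\sum_{i\ge k}2^i4^{-i-3}=\tfrac18\,2^{-k}V.
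\]
The cost of the old cycle is therefore at least $2^{-k}V/8>0$.\hfill$\square$

\section{Verifying Smoothness and Strict Convexity}\label{verify}

It remains to check that Lemma \ref{round} applies to the space $(X,p)$ of Section \ref{main} and the set $E=\{\pm\delta_\gamma:\gamma\in\Gamma\}$.

\subsection{The Norm $p$ at the Sticks}

The factors $1-\varepsilon_{\gamma[k]}$ in \eqref{p} were put there for the sake of the next lemma. Note that $\varepsilon_{\gamma[k]}$ is nonincreasing in $k$.

\begin{lemma}\label{atsticks}
The set $E$ is roundable, and $p$ is G\^ateaux differentiable at each point of $E$.
\end{lemma}

\begin{proof}
Clearly $E$ contains no segment. A point of $\overline{\conv}\,E$ has the form $(0,y)$ with $|y|_1\le1$. Suppose that $y$ has two nonzero coordinates $\gamma$ and $\beta$. If $F$ omits one of them, the expression in \eqref{p} is at most $1-\min(|y(\gamma)|,|y(\beta)|)$. If $F$ contains both, then Definition \ref{adm}(i) bounds $k$ by some $k_0=k_0(\gamma,\beta)$, and the expression is at most $1-\varepsilon_{\gamma[k_0]}|y(\gamma)|$. Thus $p(0,y)<1$, and \eqref{roundable} follows.

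We show that the derivative of $p$ at $\delta_\gamma$ is $(z,y)\mapsto y(\gamma)$. By homogeneity and density, it suffices to prove that $p(\delta_\gamma+tv)\le1+o(t)$ when $v=(z,y)$, $y$ has finite support, and $y(\gamma)=0$. Let $k_0$ be so large that no $\beta$ in the support of $y$ satisfies $0<|s_\beta-s_\gamma|\le2^{-k_0}$. The expression in \eqref{p}, evaluated at $\delta_\gamma+tv$, is at most
\[
\begin{cases}
|t|\,p(v)&\text{if }\gamma\notin F,\\
1-\varepsilon_{\gamma[k_0]}+|t|\,p(v)&\text{if }\gamma\in F,\ k<k_0,\\
1+2^{-k_0}|t|\,|z|&\text{if }\gamma\in F,\ k\ge k_0.
\end{cases}
\]
In the last case we used that $F$ misses the support of $y$. For small $t$ the first two bounds are less than $1$. As $k_0$ may be taken arbitrarily large, the proof is complete.
\end{proof}

\subsection{A Supply of Smooth Norms}

A Banach space is \emph{weakly $K$-analytic} if, in its weak topology, it is the union of the values of an upper semicontinuous compact-valued map defined on a Polish space. We use the following two results.
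\begin{itemize}
\item[(T)] If the values of such a map merely span a dense subspace, the space is still weakly $K$-analytic (Talagrand \cite{tal}).
\item[(R)] A weakly $K$-analytic space has an equivalent locally uniformly convex norm whose dual norm is strictly convex (Mercourakis \cite{merc}; see \cite[Section VII.1]{dgz}). Such norms then form a dense class \cite[Section II.4]{dgz}.
\end{itemize}
A norm whose dual norm is strictly convex is G\^ateaux differentiable away from $0$.

\begin{lemma}\label{wka}
The space $X$ is weakly $K$-analytic.
\end{lemma}

\begin{proof}
Give $\mathcal G$ the topology inherited from $\{0,1\}^\N$. Then $\Gamma$ is a Polish space, and $\gamma\mapsto\gamma[k]$ is locally constant for each $k$. We claim that if distinct points $\gamma_n$ converge to $\gamma$ in $\Gamma$, then $\delta_{\gamma_n}\to0$ weakly.

Let $L\subset\{-1,0,1\}^\Gamma$ be the pointwise closure of the set of functions whose support is $k$-admissible for some $k$. For finitely supported $y$, the norm $p(0,y)$ is equivalent to $\max_{\varphi\in L}|\sum_\beta\varphi(\beta)y(\beta)|$. So the subspace $\{z=0\}$ of $X$ embeds isomorphically in $C(L)$. By dominated convergence, it is enough to show that the support of any $\varphi\in L$ contains only finitely many $\gamma_n$.

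If not, we may assume that it contains them all. Then $\{\gamma_1,\dots,\gamma_n\}$ is $k_n$-admissible for some $k_n$. Since $2^{-k_n}\ge|s_{\gamma_1}-s_{\gamma_2}|>0$, a single $k$ serves for infinitely many $n$. But $\gamma_n[k]=\gamma[k]$ for all large $n$. This contradicts Definition \ref{adm}(ii), and proves the claim.

Let $B_Z$ be the closed unit ball of $Z\times\{0\}$. By the claim, $\gamma\mapsto B_Z\cup\{\delta_\gamma\}$ is upper semicontinuous for the weak topology. Its values are weakly compact and span a dense subspace, so (T) applies.
\end{proof}

\noindent{\it Proof of Theorem \ref{smooth}.}
Assertion (b) is Lemma \ref{wka}. By (R) and Lemma \ref{atsticks}, all parts of Lemma \ref{round} apply. We obtain an equivalent strictly convex and G\^ateaux differentiable norm $\no\cdot\ge p$ with $\no{\delta_\gamma}=1$ for all $\gamma$. Since $A$ is residual in $U$, assertion (c) follows from Theorem \ref{nonneg} and Proposition \ref{potential}.

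A unit vector outside $E$ satisfies \eqref{lur}, and so it is strongly exposed by its supporting functional. To treat $\pm\delta_\gamma$, suppose that $x_j=(z_j,y_j)$ satisfies $\no{x_j}\le1$ and $y_j(\gamma)\to1$. Then $p(x_j)\to1$. By Lemma \ref{round}(a) there are $v_j\in\conv E$ with $x_j-v_j\to0$. Since $|v_j|_1\le1$ and $v_j(\gamma)\to1$, we have $v_j\to\delta_\gamma$, and so $x_j\to\delta_\gamma$. This completes the proof of (a).\hfill$\square$

\subsection{A Consequence for Lipschitz Functions}

Following \cite{fp}, a functional $\xi\in X^*$ is an \emph{intermediate derivative} of a function $u$ at $x$ if, for every $h\in X$,
\[
\liminf_{t\downarrow0}\frac{u(x+th)-u(x)}t\le\xi(h)\le\limsup_{t\downarrow0}\frac{u(x+th)-u(x)}t.
\]
Fabian and Preiss proved that, on the spaces described in the Introduction, every Lipschitz function has an intermediate derivative on a residual set. This implies Stechkin's conjecture for those spaces. Indeed, an intermediate derivative of $\dist(\cdot,M)$ has norm at most $1$, and takes the value $-1$ on every unit vector which points to a nearest point. In a strictly convex space there is at most one such vector. Theorem \ref{smooth} therefore shows that their theorem does not extend to all smooth spaces, in contrast with the theorem of \cite{ppn} on convex functions.

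\begin{corollary}
There is a weakly $K$-analytic Banach space with a G\^ateaux differentiable norm, and a Lipschitz function on it, which has an intermediate derivative at no point of a residual subset of some ball.
\end{corollary}

\end{document}
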